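# Estimates for Betti numbers of étale sheaves on non-archimedean analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a non-archimedean field of residue characteristic $p>0$. We bound the Betti numbers of constructible sheaves with coefficients prime to $p$ on relatively compact domains of $K$-analytic spaces. The bound on the $i$-th Betti number is linear in the rank and has degree at most $i$ in a conductor measuring wild ramification. Neither the space nor the sheaf needs to be algebraic, and $K$ may have mixed characteristic. In that case no hypothesis on ramification is needed: the $i$-th Betti number of an étale cover of degree $N$ is $O(N(\log N)^i)$. These exponents are attained on polydiscs. The proof is a stationary phase argument, which also gives a new proof of the estimates of Hu and Teyssier on affine space.

## 1. Introduction

Fix a stratified complex analytic space and a compact subanalytic subset. A triangulation shows that the Betti numbers of a constructible sheaf on this subset are at most a constant times its rank. For varieties in characteristic $p$, wild ramification makes the analogous statement false. Hu and Teyssier [HT] found the right substitute: in degree $i$, the constant must be replaced by a polynomial of degree at most $i$ in the highest logarithmic conductor. Their proof uses singular supports and characteristic cycles, and applies to algebraic varieties over a field of characteristic $p$.

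The same problem arises over a non-archimedean field of residue characteristic $p$, since even the disc over $\mathbb C_p$ has many wildly ramified covers. Finiteness theorems are due to Huber and Berkovich [Hub96, Ber15], but they are not quantitative. On curves, Betti numbers are governed by Huber's index formula [Hub01] and by the variation of the Swan conductor, studied by Ramero [Ram05] and Bah [Bah]. For a sheaf defined on an algebraic model, [SFFK, Theorem 1.1] controls the nearby cycles by the complexity of the generic fibre. Tame fundamental groups are treated in [AHLS]. We know of no estimate in dimension greater than one for a wildly ramified sheaf given only on an analytic space. The goal of this paper is to provide one.

Let $K$ be an algebraically closed non-archimedean field of residue characteristic $p>0$, and let $\Lambda$ be a finite field of characteristic $\ell\neq p$. We write $\mathbb D(s)$ and $\mathbb B(s)$ for the open and closed discs of radius $s$, and put $\mathbb B=\mathbb B(1)$. We measure ramification by testing on discs.

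**Definition 1.1.** Let $\mathcal L$ be a $\Lambda$-local system on a $K$-analytic space $X$. Its *conductor* $c(\mathcal L)\in[0,\infty]$ is the infimum of the $c\geq 0$ with the following property. For every complete algebraically closed extension $L/K$ and every morphism $\gamma:\mathbb D_L(1)\to X_L$, the sheaf $\gamma^*\mathcal L$ is constant on $\mathbb D_L(e^{-c})$.

If $\mathcal F$ is constructible with respect to a stratification, $c(\mathcal F)$ is the largest conductor of its restrictions to the strata, and $\operatorname{Rk}\mathcal F$ is the largest dimension of its stalks. Our main result is the following analytic counterpart of [HT, Theorem 1.6].

**Theorem 1.2.** *Let $X$ be a $K$-analytic space without boundary, of dimension at most $n$. Let $\Sigma$ be a finite Zariski stratification of $X$ and let $Q\subset X$ be a compact analytic domain. Assume either that $K$ has characteristic zero, or that $X$ is smooth and $\Sigma$ is defined by a strict normal crossings divisor, possibly empty. Then there is a constant $C$ such that for every $\Lambda$, every $\Sigma$-constructible $\Lambda$-sheaf $\mathcal F$ on $X$ and every $i$,*
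$$h^i(Q,\mathcal F)\leq C\,(1+c(\mathcal F))^{\min(i,n)}\operatorname{Rk}\mathcal F .$$

The constant does not depend on $\ell$. If $X$ is proper, algebraic or not, we may take $Q=X$. If it is also smooth of pure dimension $n$ and $\mathcal F$ is a local system, Poincaré duality improves the exponent to $\min(i,2n-i)$.

For polydiscs the estimate is explicit.

**Theorem 1.3** (Theorem 5.1). *Let $\kappa>1$ and let $\mathcal L$ be a local system on $\mathbb D(\kappa)^n$. For every integer $d>c(\mathcal L)/\log\kappa$ prime to $p$ and every $0\leq i\leq n$,*
$$h^i(\mathbb B^n,\mathcal L)\leq (d-1)^i\operatorname{rk}\mathcal L .$$

On a closed polydisc the conductor is controlled at the generic point alone (Lemma 2.2). Letting the radii tend to infinity in characteristic $p$, we recover the estimate for affine space on which [HT] is built (Corollary 5.4).

In mixed characteristic the conductor is at most logarithmic in the rank. This gives estimates with no hypothesis on ramification.

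**Theorem 1.4.** *Assume that $K$ has characteristic zero, and let $X,\Sigma,Q$ be as in Theorem 1.2. There is a constant $C$ with the following properties.*

1. *For every finite étale morphism $f:Y\to X$ of degree $N$ and every $\ell\neq p$,*
$$h^i(f^{-1}(Q),\mathbb F_\ell)\leq C\,N\,(1+\log N)^{\min(i,n)} .$$
2. *Put $\nu=v_p(|\Lambda|^{2(p-1)}-1)$. For every $\Sigma$-constructible $\Lambda$-sheaf $\mathcal F$ with $\operatorname{Rk}\mathcal F=r\geq 1$,*
$$h^i(Q,\mathcal F)\leq C\,r\,(\nu+\log r)^{\min(i,n)} .$$

**Remark 1.5.** The exponents in all three theorems are optimal for $\mathbb B^n\subset\mathbb D(\kappa)^n$, in every degree $i\leq n$ (Examples 5.2 and 5.3). In particular, the linear bound of complex geometry is false over $\mathbb C_p$. We do not know whether the logarithms are needed when $X$ is proper. We do not treat the case $\ell=p$. Apart from Corollary 5.4, we do not treat sheaves whose conductor is unbounded near a divisor.

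### On the proof of Theorem 1.2

The essential case is the degree $n$ in Theorem 1.3. As in [HT], we twist $\mathcal L$ by a rank one sheaf that is more ramified than $\mathcal L$. Here the twist varies in a family: it is an exponential sheaf with phase $a(x_1^d+\dots+x_n^d)$. In mixed characteristic we use a truncation of Ramero's exponential sheaf [Ram98].

For $|a|$ slightly less than $1$, the twist is trivial near $\mathbb B^n$. Near the boundary of $\mathbb D(\kappa)^n$, it already oscillates on discs where $\mathcal L$ is constant. The first property embeds the cohomology we want to bound into that of the twisted sheaf. The second shows that the boundary contributes nothing, so that the twisted cohomology is locally constant in $a$. For $|a|$ very large, the twisted cohomology comes from a small neighbourhood of the origin, where $\mathcal L$ is constant, and it can be computed there.

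Lower degrees are reached by a weak Lefschetz theorem on the special fibre. General spaces are reduced to products of discs and annuli by the methods of Achinger [Ach] and Kiehl [Kie].

### Linear overview

Section 2 studies the conductor and bounds it in mixed characteristic. Section 3 proves two vanishing theorems for products of discs and annuli. Section 4 contains the stationary phase argument. Section 5 proves Theorem 1.3 and gives the examples. Section 6 proves Theorems 1.2 and 1.4.

**Notation 1.6.**

- Analytic spaces are separated strictly analytic Berkovich spaces. Smooth spaces have no boundary.
- An *extension* of $K$ is always complete and algebraically closed. The residue field of $K$ is $k$.
- A divisor has *strict normal crossings* if its components are smooth and it is locally the pullback of a union of coordinate hyperplanes by an étale map to affine space.
- We use the étale cohomology of [Ber93]: base change for $Rf_!$, the Künneth formula, Poincaré duality, the comparison theorems, and the fact that the cohomology of a compact domain is the colimit of that of its neighbourhoods.
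- Extending $K$ or $\Lambda$ preserves Betti numbers and does not increase conductors. We may therefore assume that $|K^\times|=\mathbb R_{>0}$, and we enlarge $\Lambda$ freely when proving bounds in terms of conductors.

## 2. Conductors of analytic local systems

It follows from Definition 1.1 that pullback does not increase the conductor, and that $c(\mathcal L^\vee)=c(\mathcal L)$.

**Notation 2.1.** Let $\xi$ be the Gauss point of $\mathbb B(s)^n$. Let $L$ be the completed algebraic closure of $\mathcal H(\xi)$, and let $\bar\xi$ be the tautological $L$-point. For $\rho\leq s$, we call $\bar\xi+\mathbb D_L(\rho)^n$ the *generic polydisc of radius $\rho$*. Let $J$ be the inertia group of $\mathcal H(\xi)$. The value group of $\mathcal H(\xi)$ is divisible, so $J$ is a pro-$p$ group.

The next lemma is a form of Dwork's transfer principle.

**Lemma 2.2.** *Let $\mathcal L$ be a local system on $\mathbb B(s)^n$ that is constant on the generic polydisc of radius $\rho$. Then $\mathcal L$ is constant on every open polydisc of radius $\rho$ in $\mathbb B(s)^n$, over every extension of $K$, and $c(\mathcal L)\leq\log(s/\rho)$. In particular, every local system on $\mathbb B(s)^n$ has finite conductor.*

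*Proof.* Let $Y=\mathcal M(A)$ be the finite étale cover parametrizing bases of $\mathcal L$. The divided derivatives $\partial^{[\alpha]}$ extend uniquely to $A$. The formal section of $Y$ through a geometric point $y$ converges on the open polydisc of radius $\rho$ if and only if
$$\sup_\alpha|\partial^{[\alpha]}f(y)|\,\sigma^{|\alpha|}<\infty\qquad\text{for all } f\in A \text{ and } \sigma<\rho .$$
By hypothesis this holds at the finitely many points above $\xi$. Every element of $A$ attains its maximum at one of these points, so it holds for all $y$.

A morphism $\gamma:\mathbb D(1)\to\mathbb B(s)^n$ satisfies $|\gamma_j(h)-\gamma_j(0)|\leq s|h|$, which gives the bound on the conductor. Finally, every local system is constant near the rational point $\bar\xi$, so the hypothesis holds for some $\rho>0$. ∎

Statements of the following kind go back to Dwork–Robba [DR] and Lütkebohmert [Lüt]. We include a proof of the form we need.

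**Proposition 2.3.** *Assume that $K$ has characteristic zero, and put $\omega=|p|^{p/(p-1)}$. Let $X$ be any analytic space.*

1. *If $f:Y\to X$ is finite étale of degree $N$, then $c(f_*\Lambda)\leq \log(1/\omega)\log_pN$.*
2. *If $\mathcal L$ is a local system of rank $r\geq 1$ on $X$, then $c(\mathcal L)\leq\log(1/\omega)\,(\nu+2\log_pr)$, with $\nu$ as in Theorem 1.4.*

*Proof.* Pull the sheaf back to a disc $\mathbb D(1)$ and restrict it to $\mathbb B(s)$ with $s<1$. For $t\leq s$, let $P_t$ be its monodromy group on the generic disc of radius $t$.

An element $g$ of the valuation ring of $\mathcal H(\xi)$ defines a function on the generic disc of radius $s$, and $|g-g(\bar\xi)|<1$ everywhere on it. By Hensel's lemma, unramified extensions of $\mathcal H(\xi)$ split over this disc. Hence $P_s$ is a subquotient of $J$, and so is a $p$-group.

Every $\mathbb Z/p$-cover of $\mathbb D(t)$ splits over $\mathbb D(t\omega)$. Indeed, over $\mathbb B(t')$ with $t'<t$ it is given by $y^p=u$, where $u$ is a unit with $u(0)=1$. Then $|u(h)-1|\leq|h|/t'$, and the binomial series for $u^{1/p}$ converges when $|u-1|<\omega$. It follows that $P_{t\omega}$ lies in the Frattini subgroup $\Phi(P_t)=P_t^p[P_t,P_t]$.

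Thus, if the iterate $\Phi^j(P_s)$ is trivial, the sheaf is constant on the generic disc of radius $s\omega^j$. By Lemma 2.2 it is constant on $\mathbb D(s\omega^j)$. It remains to bound $j$ independently of $s$, and to let $s$ tend to $1$.

Suppose a $p$-group $P$ acts transitively on a set with more than one element. A point stabilizer lies in a normal subgroup of index $p$, so the orbits of $\Phi(P)$ are smaller by a factor of at least $p$. For $P\subset S_N$ we can therefore take $j=\lfloor\log_pN\rfloor$. This proves (1).

A $p$-subgroup $P\subset GL_r(\Lambda)$ is monomial over $\overline\Lambda$. By the preceding paragraph, $\Phi^{\lfloor\log_pr\rfloor}(P)$ is diagonal. The eigenvalues of its elements have degree $m\leq r$ over $\Lambda$, and
$$v_p(|\Lambda|^m-1)\leq v_p(|\Lambda|^{2(p-1)m}-1)=\nu+v_p(m).$$
So this abelian group has exponent at most $p^\nu r$. On an abelian $p$-group, $\Phi$ is the subgroup of $p$-th powers. This proves (2). ∎

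## 3. Vanishing theorems on boxes

**Definition 3.1.** A *box* of dimension $n$ is given by $n$ factors. Each is either a disc, for which we put $R_j=1$, or an annulus with a parameter $R_j\geq1$. For $t>1$ we put, respectively,
$$A_j(t)=\{|x_j|<t\},\qquad A_j(t)=\{(tR_j)^{-1}<|x_j|<tR_j\},$$
and $\Omega(t)=\prod_jA_j(t)$. For $t\geq1$, the closed box $\overline\Omega(t)$ is defined by the corresponding non-strict inequalities.

**Proposition 3.2.** *Let $W=\prod_jA_j(t_j)$ and $W'=\prod_jA_j(t'_j)$ with $1<t'_j\leq t_j$. Let $\mathcal F$ be a local system on $W$. Then:*

1. *$H^i_c(W,\mathcal F)=0$ for $i<n$;*
2. *the map $H^n_c(W',\mathcal F)\to H^n_c(W,\mathcal F)$ is injective.*

*Proof.* We use induction on $n$, over all base fields. The case $n=0$ is trivial. Write $W=A\times T$, where $A$ is the first factor, and put $m=n-1$. Let $\pi:W\to A$ be the projection. By induction, $R^i\pi_!\mathcal F=0$ for $i<m$. Put $\mathcal G=R^m\pi_!\mathcal F$.

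We claim that every local section $s$ of $\mathcal G$ has open support. Let $\bar y$ be a geometric point with $s_{\bar y}\neq0$. By Poincaré duality, there is $v\in H^m(T_{\bar y},\mathcal F^\vee(m))$ with $\langle s_{\bar y},v\rangle\neq0$. Near $\bar y$, the section $s$ comes from a section $s'$ of $R^m\pi'_!\mathcal F$, where $\pi':A\times T'\to A$ and $T'\subset T$ is obtained by strictly shrinking every factor.

Let $\overline T'\subset T$ be the corresponding compact box. By base change for $A\times\overline T'\to A$, the restriction of $v$ to $\overline T'_{\bar y}$ extends to an étale neighbourhood of $\bar y$. The trace of its cup product with $s'$ is a section of the constant sheaf $\Lambda$, and it is nonzero at $\bar y$. Hence $s'$ has nonzero stalks near $\bar y$. So does $s$, by (2) in dimension $m$. This proves the claim.

Let $Z$ be $A$ or $A-A_1(t'_1)$. No connected component of $Z$ is compact. The support of a section of $\mathcal G|_Z$ is open and closed, so $H^0_c(Z,\mathcal G)=0$. The Leray spectral sequence gives $H^i_c(Z\times T,\mathcal F)=0$ for $i<n$.

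For $Z=A$, this is (1). For $Z=A-A_1(t_1')$, it gives (2) when only the first factor is shrunk. The general case of (2) follows by shrinking the factors one at a time. ∎

**Recollection 3.3.** Let $\mathfrak X$ be a formal $\mathcal O_K$-scheme of topologically finite presentation, with generic fibre $X$. The nearby cycle functor $R\Psi$ of [Ber94] commutes with direct images, and $R\Gamma(X,-)=R\Gamma(\mathfrak X_k,R\Psi(-))$. We need two further facts.

(a) Suppose that $\mathfrak X$ is the completion of a finitely presented affine $\mathcal O_K$-scheme whose generic fibre is smooth of pure dimension $n$. For a local system $\mathcal L$ on $X$, the complex $R\Psi\mathcal L[n]$ is constructible and perverse. Indeed, by Elkik's approximation theorem [GR, §5.4], $\mathcal L$ comes from the generic fibre of an étale neighbourhood of the special fibre. By [Ber94, §5], $R\Psi\mathcal L$ is then the algebraic nearby cycle complex. Algebraic nearby cycles preserve constructibility and perversity [HS].

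(b) Let $\bar\eta$ be a geometric generic point of $\mathbb A^m_k$, and let $\mathcal G$ be a bounded below complex on $\mathbb B^m$. The only point specializing to the generic point is the Gauss point $\xi$, and étale neighbourhoods of $\bar\eta$ induce the unramified extensions of $\mathcal H(\xi)$. Hence $(R\Psi\mathcal G)_{\bar\eta}=R\Gamma(J,\mathcal G_{\bar\xi})$. Since $J$ is pro-$p$,
$$\mathcal H^t(R\Psi\mathcal G)_{\bar\eta}=(\mathcal H^t\mathcal G_{\bar\xi})^J .\tag{3.3.1}$$

For $I\subset\{1,\dots,n\}$, an *$I$-slice* of a box is obtained by giving the coordinates $x_j$, $j\in I$, fixed values in an extension of $K$. It is a box of dimension $n-|I|$ over that extension.

**Proposition 3.4.** *Let $\mathcal L$ be a local system on $B=\overline\Omega(1)$, and let $i<n$.*

1. *For each nonempty $I$, there is a disjoint union $B_I$ of at most $2^{|I|}$ $I$-slices of $B$ such that*
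$$h^i(B,\mathcal L)\leq\sum_{I\neq\emptyset}h^{i-|I|+1}(B_I,\mathcal L).$$
2. *If $B=\mathbb B^n$, then after a change of coordinates in $GL_n(\mathcal O_K)$ there is a $\{1\}$-slice $B'$ with $h^i(B,\mathcal L)\leq h^i(B',\mathcal L)$.*

*Proof.* An annulus factor has the formal model $\mathcal O_K\langle y,z\rangle/(yz-\varpi)$ with $|\varpi|=R_j^{-2}$. The function $y+z$ makes this model finite of degree $2$ over the formal affine line. Taking the identity on disc factors, we obtain a finite morphism $\phi:B\to\mathbb B^n$ that extends to a finite morphism of models. Put $M=R\Psi\phi_*\mathcal L$. Then $M[n]$ is perverse on $\mathbb A^n_k$, and $H^i(B,\mathcal L)=H^i(\mathbb A^n_k,M)$.

Let $\pi_I$ be the projection to the coordinates in $I$. Let $B_I$ be the geometric fibre of $\pi_I\phi$ over the Gauss point of $\mathbb B^I$. Its reduction is a disjoint union of at most $2^{|I|}$ slices. By (3.3.1) and base change,
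$$\dim(R^t\pi_{I*}M)_{\bar\eta}\leq h^t(B_I,\mathcal L).\tag{3.4.1}$$

Let $\overline M$ be the derived direct image of $M$ on $(\mathbb P^1)^n$. Extend $k$ to an algebraically closed field containing independent transcendentals $\tau_1,\dots,\tau_n$. Put $Y=\bigcup_j\{x_j=\tau_j\}\subset(\mathbb P^1)^n$. The complement of $Y$ is affine, and $\overline M[n]\in{}^pD^{\geq0}$. By Artin vanishing for compact supports, the map
$$H^i(\mathbb A^n,M)\longrightarrow H^i(Y,\overline M)$$
is injective for $i<n$.

The Mayer–Vietoris spectral sequence bounds the target by the groups $H^{i-|I|+1}(Y_I,\overline M)$, where $Y_I=\{x_j=\tau_j,\ j\in I\}$. By proper base change, $H^t(Y_I,\overline M)=(R^t\pi_{I*}M)_{\bar\eta}$. Now (3.4.1) proves (1).

For (2) we use Deligne's affine weak Lefschetz theorem [Kat, Corollary 3.4.1]. It says that for $i<n$, restriction to a general affine hyperplane is injective on $H^i(\mathbb A^n_k,M)$. After a linear change of coordinates, which we lift to $\mathcal O_K$, this applies to $\{x_1=b\}$ for all but finitely many $b\in k$. Generic base change gives $h^i(\mathbb A^n_k,M)\leq\dim(R^i\pi_{\{1\}*}M)_{\bar\eta}$, and we conclude by (3.4.1). ∎

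## 4. A stationary phase estimate

**Construction 4.1.** Fix $T>1$. After enlarging $\Lambda$, we define an algebraic rank one local system $\mathcal A$ as follows.

- If $K$ has characteristic $p$, then $\mathcal A$ is attached to the cover $y^p-y=z$ of $\mathbb A^1$ and a nontrivial character of $\mathbb F_p$.
- If $K$ has characteristic zero, choose $m\geq1$ and $\epsilon\in K$ with $|\epsilon|=|p|^{m+1/(p-1)}\leq T^{-1}$. Then $\mathcal A$ is attached to the cover $y^{p^m}=1+\epsilon z$ of $\mathbb A^1-\{-1/\epsilon\}$ and a faithful character of $\mu_{p^m}$.

In both cases $\mathcal A$ restricts to a local system on $\mathbb D(T)$.

**Lemma 4.2.** *The sheaf $\mathcal A$ is constant on $\mathbb D(1)$. Over every extension of $K$, for $z\in\mathbb D(T)$ and $1<s\leq T$, we have $R\Gamma_c(z+\mathbb D(s),\mathcal A)=0$.*

*Proof.* The series $-\sum_jz^{p^j}$ and $(1+\epsilon z)^{1/p^m}$ have radius of convergence exactly $1$. So $\mathcal A$ is constant on $\mathbb D(1)$ and is not constant on $\mathbb D(s)$ for $s>1$.

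Give $\mathbb D(T)$ the group law $z*z'=z+z'$ in characteristic $p$, and $z*z'=z+z'+\epsilon zz'$ in characteristic zero. The pullback of $\mathcal A$ by $*$ is $\mathcal A\boxtimes\mathcal A$. The disc $G=\mathbb D(s)$ is a subgroup, and $z+\mathbb D(s)$ is a coset of $G$. It is therefore enough to show that $V=R\Gamma_c(G,\mathcal A)$ vanishes.

Push $\mathcal A\boxtimes\mathcal A$ forward with compact supports along the first projection $G\times G\to G$. The result is $\mathcal A\otimes V$. The automorphism $(z,z')\mapsto(z,z*z')$ shows that it is also the constant complex $V$. If $V\neq0$, then $\mathcal A|_G$ is constant, a contradiction. ∎

The next lemma is the sheaf version of averaging an exponential sum over shifts.

**Lemma 4.3.** *Let $0<\sigma\leq1$ and put $G=1+\mathbb D(\sigma)\subset\mathbb G_m$. Let $\mathcal G$ be a sheaf on $\mathbb G_m^{\rm an}$. Assume that $R\Gamma_c(xG_L,\mathcal G)=0$ for every extension $L$ and every $x\in L^\times$. Then $R\Gamma_c(\mathbb G_m^{\rm an},\mathcal G)=0$.*

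*Proof.* Let $\mu:\mathbb G_m^{\rm an}\times G\to\mathbb G_m^{\rm an}$ be multiplication. Projecting to the first factor shows that $R\Gamma_c(\mathbb G_m^{\rm an}\times G,\mu^*\mathcal G)=0$. The automorphism $(x,g)\mapsto(xg,g)$ identifies this complex with $R\Gamma_c(\mathbb G_m^{\rm an},\mathcal G)(-1)[-2]$. ∎

**Construction 4.4.** Fix a box, a number $\kappa>1$, and a positive integer $d$ prime to $p$. Let $\mathcal L$ be a local system on $\Omega(\kappa)$ of finite conductor, and put $\rho=e^{-c(\mathcal L)}$. For a disc factor, put
$$g_j(x)=x^d,\qquad \delta_j(x)=|x|^d.$$
For an annulus factor, choose $\beta_j$ with $|\beta_j|=R_j^{-d}$ and put
$$g_j(x)=\beta_j(x^d+x^{-d}),\qquad\delta_j(x)=|x^d-x^{-d}|.$$
For $t>1$ we have $A_j(t)=\{\delta_j<(tR_j)^d\}$, and $|g_j|<t^d$ on this set. For $a$ in an extension of $K$ with $|a|\kappa^d\leq T$, define local systems on $\Omega(\kappa)$ by
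$$\mathcal N_a=\boxtimes_j\,(ag_j)^*\mathcal A,\qquad\mathcal F_a=\mathcal L\otimes\mathcal N_a .$$

**Lemma 4.5** (Non-stationary phase). *Let $0<\sigma\leq\rho$. For each $j$, let $\theta_j$ satisfy*
$$\sigma\leq\theta_j\leq(\kappa R_j)^d,\qquad |a|\,\sigma\,\theta_j>R_j^d .$$
*Put $U_j=\{\delta_j<\theta_j\}$. Then the map*
$$R\Gamma_c\Big(\prod_jU_j,\mathcal F_a\Big)\longrightarrow R\Gamma_c(\Omega(\kappa),\mathcal F_a)$$
*is an isomorphism.*

*Proof.* Put $G=1+\mathbb D(\sigma)$ and $Z_j=A_j(\kappa)-U_j$. Let $x$ be a geometric point of $Z_j$, so that $\delta_j(x)\geq\sigma$. We claim that $\delta_j$ is constant on $xG$, and that $g_j$ maps $xG$ isomorphically onto the open disc of centre $g_j(x)$ and radius $\sigma\delta_j(x)R_j^{-d}$.

Since $p\nmid d$, the map $h\mapsto(1+h)^d-1$ is an isometric automorphism of $\mathbb D(1)$. So we may work with the coordinate $u=x^d$. The claim is then clear for a disc factor. For an annulus factor, we have
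$$u(1+h)+\frac1{u(1+h)}-u-\frac1u=h\Big(u-\frac1u+\frac h{u(1+h)}\Big).$$
For $|h|<\sigma$, both $|hu|$ and $|h/u|$ are smaller than $|u-u^{-1}|$. This gives both parts of the claim.

In particular, $Z_j$ is a union of cosets of $G$. The function $ag_j$ maps each of them isomorphically onto a disc of radius greater than $1$ in $\mathbb D(T)$.

Fix the other coordinates, over any extension of $K$. The disc $x(1+\mathbb D(1))$ lies in $A_j(\kappa)$ and $\sigma\leq\rho$, so $\mathcal L$ is constant on $xG$. Lemma 4.2 gives $R\Gamma_c(xG,\mathcal F_a)=0$. Lemma 4.3, applied to the extension by zero from $Z_j$, then gives $R\Gamma_c(Z_j,\mathcal F_a)=0$.

By base change, the compactly supported cohomology of $\mathcal F_a$ vanishes on the product of $Z_j$ with any open subsets of the other factors. We may therefore replace the factors $A_j(\kappa)$ by the $U_j$, one at a time. ∎

As $\sigma$ tends to $0$, the set $\{\delta_j<\sigma\}$ becomes a finite disjoint union of open discs whose radii tend to $0$. Their centres are $0$ for a disc factor, and the roots of $x^{2d}=1$ for an annulus factor.

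**Lemma 4.6.** *Let $a\neq0$, and let $U\subset A_j(\kappa)$ be a finite disjoint union of open discs. Then $h^1_c(U,(ag_j)^*\mathcal A)$ is at most $d-1$ for a disc factor, and at most $2d$ for an annulus factor.*

*Proof.* The sheaf $\mathcal M=(ag_j)^*\mathcal A$ is a local system on an affine algebraic curve $Y$. In characteristic $p$, this curve is $\mathbb A^1$ or $\mathbb G_m$, and $\mathcal M$ has Swan conductor $d$ at each puncture. In characteristic zero, we also remove the zeros of $1+\epsilon ag_j$, of which there are at most $d$ or $2d$ respectively.

In both characteristics, $-\chi_c(Y,\mathcal M)$ is at most $d-1$ or $2d$ respectively. Since $p\nmid d$, the sheaf $\mathcal M$ is ramified at $\infty$. Hence $H^2_c(Y,\mathcal M)=0$, and $h^1_c(Y,\mathcal M)$ satisfies the stated bound.

The complement $Y^{\rm an}-U$ is connected and not compact, so $H^0_c(Y^{\rm an}-U,\mathcal M)=0$. Therefore $H^1_c(U,\mathcal M)$ injects into $H^1_c(Y^{\rm an},\mathcal M)=H^1_c(Y,\mathcal M)$. ∎

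**Proposition 4.7.** *In the setting of Construction 4.4, assume that $\rho\kappa^d>1$. Let $b$ be the number of annulus factors. For all $t>1$ close enough to $1$,*
$$h^n_c(\Omega(t),\mathcal L)\leq(d-1)^{n-b}(2d)^b\operatorname{rk}\mathcal L .$$

*Proof.* We make the following choices, in order.

1. Choose $1<t_1<\kappa$ and $0<a_0<1$ with $\rho\,a_0\,t_1^d>1$.
2. Choose $\sigma\leq\rho$ so small that each $U_j=\{\delta_j<\sigma\}$ is a finite disjoint union of open discs, and $\mathcal L$ is constant on every component of $\prod_jU_j$. This is possible because these components shrink to finitely many $K$-points.
3. Choose $a_1>1$ with $a_1\sigma^2>R_j^d$ for all $j$.
4. Put $T=a_1\kappa^d$ and construct $\mathcal A$.

Let $S$ be the closed annulus $\{a_0\leq|a|\leq a_1\}$. The $\mathcal F_a$ are the fibres of a local system $\mathcal F$ on $\Omega(\kappa)\times S$. Let $\pi$ be the projection to $S$, and put $\mathcal G=R^n\pi_!\mathcal F$.

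*Step 1: $\mathcal G$ is a local system.* Let $\pi_1$ be the restriction of $\pi$ to $\Omega(t_1)\times S$. Apply Lemma 4.5 at every geometric point of $S$, with $\rho$ in the role of $\sigma$ and with $\theta_j=(t_1R_j)^d$. It shows that $R^n\pi_{1!}\mathcal F\to\mathcal G$ is an isomorphism.

We now pass to the associated adic spaces. The morphisms $\pi$ and $\pi_1$ are partially proper. Their direct images with compact support are therefore the overconvergent sheaves attached to those of Berkovich [Hub96, §8.3]. In the adic setting, both inclusions $\Omega(t_1)\subset\overline\Omega(t_1)\subset\Omega(\kappa)$ are open immersions. So our isomorphism factors through $R^n\bar\pi_{1!}\mathcal F$, where $\bar\pi_1:\overline\Omega(t_1)\times S\to S$ is the projection.

The adic morphism $\bar\pi_1$ is smooth, separated and quasi-compact. For such morphisms, direct images with compact support preserve constructible sheaves of torsion prime to $p$ [Hub96, Theorem 6.2.2]. Thus $\mathcal G$ is a direct summand of a constructible sheaf, hence is constructible. A constructible overconvergent sheaf is locally constant [Hub96, §2.7]. Since $S$ is connected, $h^n_c(\Omega(\kappa),\mathcal F_a)$ does not depend on $a\in S$.

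*Step 2: the fibre at $|a|=a_1$.* Apply Lemma 4.5 with $\theta_j=\sigma$. We have $H^0_c(U_j,(ag_j)^*\mathcal A)=0$, so the choice of $\sigma$ and the Künneth formula give
$$h^n_c(\Omega(\kappa),\mathcal F_a)=\operatorname{rk}\mathcal L\cdot\prod_jh^1_c(U_j,(ag_j)^*\mathcal A).$$
By Lemma 4.6, this is at most $(d-1)^{n-b}(2d)^b\operatorname{rk}\mathcal L$.

*Step 3: the fibre at $|a|=a_0$.* Let $t>1$ satisfy $a_0t^d\leq1$. Then $|ag_j|<1$ on $A_j(t)$, so $\mathcal N_a$ is constant on $\Omega(t)$ by Lemma 4.2. Proposition 3.2 gives an injection
$$H^n_c(\Omega(t),\mathcal L)\simeq H^n_c(\Omega(t),\mathcal F_a)\hookrightarrow H^n_c(\Omega(\kappa),\mathcal F_a).$$
Steps 1 and 2 bound the dimension of the target. ∎

## 5. Estimates for Betti numbers on boxes

**Theorem 5.1.** *For each $n$ there is a constant $C_n$ with the following property. Let $\mathcal L$ be a local system on a box $\Omega(\kappa)$ of dimension $n$, and let $d>c(\mathcal L)/\log\kappa$ be an integer prime to $p$. Then $H^i(\overline\Omega(1),\mathcal L)=0$ for $i>n$, and*
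$$h^i(\overline\Omega(1),\mathcal L)\leq C_n\,d^i\operatorname{rk}\mathcal L\qquad(0\leq i\leq n).$$
*If all the factors are discs, then $h^i(\mathbb B^n,\mathcal L)\leq(d-1)^i\operatorname{rk}\mathcal L$.*

*Proof.* We have $H^i(\overline\Omega(1),\mathcal L)=\varinjlim_{t\to1}H^i(\Omega(t),\mathcal L)$. By Poincaré duality, $H^i(\Omega(t),\mathcal L)$ is dual to $H_c^{2n-i}(\Omega(t),\mathcal L^\vee)$, up to a Tate twist. Proposition 3.2 gives the vanishing for $i>n$. Proposition 4.7, applied to $\mathcal L^\vee$, gives both bounds for $i=n$.

For $i<n$ we use induction on $n$, over all base fields. The restriction of $\mathcal L$ to a slice of $\Omega(\kappa)$ satisfies the same hypothesis, with the same $d$. The general bound follows from Proposition 3.4(1), where only degrees at most $i$ occur on the right-hand side. The bound for polydiscs follows from Proposition 3.4(2). ∎

**Example 5.2.** Let $K$ have characteristic $p$, and let $e$ be a positive integer prime to $p$. Let $\mathcal L$ be the Artin–Schreier sheaf of $x_1^e+\dots+x_i^e$ on $\mathbb D(\kappa)^n$. By the Schwarz lemma, $c(\mathcal L)\leq e\log\kappa$. The sheaf extends to the formal model of $\mathbb B^n$, so its cohomology there is that of the corresponding sheaf on $\mathbb A^n_k$. Hence $h^i(\mathbb B^n,\mathcal L)=(e-1)^i$. Theorem 1.3 is thus optimal up to a bounded shift of $d$.

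The restriction of $\mathcal L$ to $\mathbb B^n$ has conductor $0$. So Theorem 1.2 would be false for sheaves defined only on $Q$.

**Example 5.3.** Let $K$ have characteristic zero, and put $\lambda=\zeta_p-1$. For $m$ large, let $e$ be the largest integer prime to $p$ with $\kappa^e|p|^{m-1}\leq1$. Then $e$ grows linearly with $m$. The equation
$$y^{p^m}=1+p^{m-1}\lambda^px^e$$
defines a finite étale cover $Y\to\mathbb D(\kappa)$ of degree $p^m$.

We have $|j!|\geq|\lambda|^{j-1}$ for $j\geq1$. The binomial series therefore shows that, on $\mathbb B$, the right-hand side is the $p^{m-1}$-th power of a function $u=1+\lambda^p(x^e+v)$ with $|v|<1$. So $Y|_{\mathbb B}$ is a disjoint union of $p^{m-1}$ copies of $\{y^p=u\}$. The substitution $y=1+\lambda w$ gives each copy a smooth formal model with special fibre $w^p-w=x^e$. Hence
$$h^1(Y|_{\mathbb B},\mathbb F_\ell)=p^{m-1}(p-1)(e-1).$$

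The cover $Y^n\to\mathbb D(\kappa)^n$ has degree $N=p^{mn}$. By the Künneth formula, its $i$-th Betti number over $\mathbb B^n$ is at least $p^{-n}N(e-1)^i$ for $0\leq i\leq n$. This is of order $N(\log N)^i$. The direct image of $\mathbb F_\ell$ has rank $N$, and conductor $O(\log N)$ by Proposition 2.3. So the exponents in Theorems 1.2, 1.3 and 1.4 are optimal in mixed characteristic.

We now recover [HT, Theorem 1.3], with different constants.

**Corollary 5.4.** *Let $k_0$ be an algebraically closed field of characteristic $p$, and let $\mathcal L$ be a local system on $\mathbb A^n_{k_0}$. Let $\operatorname{lc}_H(\mathcal L)$ be its logarithmic conductor along the hyperplane at infinity. For every integer $d>\operatorname{lc}_H(\mathcal L)$ prime to $p$ and every $i\leq n$,*
$$h^i(\mathbb A^n_{k_0},\mathcal L)\leq(d-1)^i\operatorname{rk}\mathcal L .$$

*Proof.* Choose $K\supset k_0$ inducing the trivial absolute value on $k_0$. Put $z_0=1/x_n$, and $z_j=x_j/x_n$ for $0<j<n$. For $R>1$, the Gauss point of $\mathbb B(R)^n$ induces on $k_0(x_1,\dots,x_n)$ the valuation along $H$, with $|z_0|=1/R$.

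Let $c'>\operatorname{lc}_H(\mathcal L)$. We use the description of the Abbes–Saito filtration by logarithmic tubular neighbourhoods [Sai, §1.2]. It says that, over the completed algebraic closure of the local field at $H$, the sheaf $\mathcal L$ is constant on the polydisc of points
$$\big(z_0(1+h_0),\ z_1+h_1,\ \dots,\ z_{n-1}+h_{n-1}\big),\qquad|h_j|<|z_0|^{c'} .$$
In the coordinates $x_j$, this is the generic polydisc of radius $R^{1-c'}$. By Lemma 2.2, the conductor of $\mathcal L$ on $\mathbb B(R)^n$ is at most $\operatorname{lc}_H(\mathcal L)\log R$.

Fix $s$. For $R$ large, we have $d>\operatorname{lc}_H(\mathcal L)\log R/\log(R/s)$. Theorem 5.1, rescaled, gives $h^i(\mathbb B(s)^n,\mathcal L)\leq(d-1)^i\operatorname{rk}\mathcal L$. The cohomology of $\mathbb A^{n,\rm an}_K$ is the inverse limit of these finite groups, so it satisfies the same bound. The comparison theorem concludes the proof. ∎

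## 6. Estimates for Betti numbers of étale sheaves

Let $X$ be smooth of pure dimension $n$. Let $D$ be a strict normal crossings divisor, with complement $j:X-D\hookrightarrow X$, and let $Q\subset X$ be a compact domain. We call the triple $(X,D,Q)$ *bounded* if there is a constant $C$ such that
$$h^i(Q,j_!\mathcal L)\leq C\,(1+c(\mathcal L))^{\min(i,n)}\operatorname{rk}\mathcal L$$
for all $\Lambda$, all $i$ and all local systems $\mathcal L$ on $X-D$.

Two reductions will be used repeatedly. First, it suffices to prove boundedness after replacing $X$ by an open neighbourhood of $Q$. Second, suppose that $Q$ is a finite union of compact domains. By the Mayer–Vietoris spectral sequence, it suffices to prove boundedness for all their nonempty intersections.

### Dévissage

**Definition 6.1.** An affinoid domain $V\subset X$ is *overconvergent* if the functions defined on a neighbourhood of $V$ in $X$ are dense in $\mathcal O(V)$.

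A rational domain of an affinoid $V'\subset X$ is overconvergent if it lies in the interior of $V'$. The property is preserved by finite intersections and by restriction to closed analytic subspaces. It is also preserved by imposing $|y|\leq\epsilon$ or $|y|\geq\epsilon$, where $y$ is analytic near $V$. By the Gerritzen–Grauert theorem, a compact domain in a space without boundary is a finite union of overconvergent affinoids. These can be taken subordinate to any open cover.

The map in the next lemma is that of Achinger [Ach, §6]. We check that it extends beyond the boundary.

**Lemma 6.2.** *Let $y:Y\to\mathbb A^m$ be étale, and let $V\subset Y$ be a nonempty overconvergent affinoid. There are $\kappa>1$, an open neighbourhood $W$ of $V$, and a finite étale map $\phi:W\to\mathbb D(\kappa)^m$ such that $\phi^{-1}(\mathbb B^m)=V$ and $c(\phi_*\Lambda)<\infty$.*

*Proof.* Choose a Noether normalization $t:V\to\mathbb B^m$. A morphism of affinoids is finite if and only if its reduction is finite [BGR, §6.3.5]. So finiteness is preserved by perturbations of supremum norm less than $1$, and we may assume that the $t_i$ are analytic near $V$.

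Choose $\varpi\in K^\times$ with $|\varpi y_i|<1$ on $V$ for all $i$. Then choose $q$, a power of $p$, with $|q\,\partial t_i/\partial y_j|<|\varpi|$ on $V$ for all $i,j$. Put
$$\phi_i=t_i^q+\varpi y_i .$$
The map $\phi:V\to\mathbb B^m$ is finite and has invertible Jacobian. It is therefore finite étale, and $\phi$ is étale near $V$.

A finite morphism has no boundary, so $V$ is open in $\phi^{-1}(\mathbb B^m)$. Choose a compact neighbourhood $W_0$ of $V$, contained in the étale locus of $\phi$, with $W_0\cap\phi^{-1}(\mathbb B^m)=V$. The image of the topological boundary of $W_0$ is compact and disjoint from $\mathbb B^m$. It is thus disjoint from $\mathbb B(\kappa)^m$ for some $\kappa>1$.

The map $W_0\cap\phi^{-1}(\mathbb B(\kappa)^m)\to\mathbb B(\kappa)^m$ is étale and topologically proper, hence finite. Its conductor is finite by Lemma 2.2. We take for $W$ the preimage of $\mathbb D(\kappa)^m$. ∎

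The following is a form of Kiehl's tubular neighbourhood theorem [Kie].

**Lemma 6.3.** *Let $y:Y\to\mathbb A^m$ be étale, and let $V\subset Y$ be an affinoid domain. Put $Z=\{y_1=0\}$ and $V_0=V\cap Z$, and assume that $V_0\neq\emptyset$. There are an open neighbourhood $Z_0$ of $V_0$ in $Z$, a number $\epsilon>0$, and an open immersion $\theta:\mathbb D(2\epsilon)\times Z_0\to Y$ over $\mathbb A^m$ such that*
$$\theta(\mathbb B(\epsilon)\times V_0)=V\cap\{|y_1|\leq\epsilon\}.$$

*Proof.* Both $Y$ and $\mathbb A^1\times Z$ are étale over $\mathbb A^m$. Their fibre product contains a diagonal copy of $Z$, and each projection maps this copy isomorphically onto $Z$. An étale map is a local isomorphism at a point where it induces an isomorphism of completed residue fields [Ber93, §3.4]. Both projections are therefore open immersions near the compact set $V_0$. This gives $\theta$ on $\mathbb D(2\epsilon_0)\times Z_0$, for some $\epsilon_0$ and $Z_0$.

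The domains $\theta(\mathbb B(\epsilon_0)\times V_0)$ and $V$ have the same intersection with $Z$. In the associated adic space, their symmetric difference is a constructible subset of a quasi-compact open subset. It does not meet $Z=\bigcap_{\epsilon>0}\{|y_1|\leq\epsilon\}$. By compactness of the constructible topology, it does not meet $\{|y_1|\leq\epsilon\}$ for some $\epsilon\leq\epsilon_0$. ∎

**Proposition 6.4.** *Every triple $(X,D,Q)$ is bounded.*

*Proof.* By the two reductions, it is enough to prove the following statement for $b=0$. We prove it for all $m$ and $b$, by induction on $e$.

> Let $y:Y\to\mathbb A^m$ be étale, and let $V\subset Y$ be an overconvergent affinoid. Let $0\leq e\leq m$, $b\geq0$ and $\kappa>1$. Write $z_1,\dots,z_b$ for the coordinates on $\mathbb D(\kappa)^b$. Then the triple
> $$\big(Y\times\mathbb D(\kappa)^b,\ \{y_1\cdots y_e\,z_1\cdots z_b=0\},\ V\times\mathbb B^b\big)$$
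> is bounded.

Suppose first that $e=0$, and put $n=m+b$. Let $\phi:W\to\mathbb D(\kappa)^m$ be given by Lemma 6.2, after decreasing $\kappa$. Put $c_0=c(\phi_*\Lambda)$, which does not depend on $\Lambda$. Let $\mathcal M$ be the direct image of $\mathcal L$ under $\phi\times\mathrm{id}$. It is a local system on $\mathbb D(\kappa)^m\times(\mathbb D(\kappa)-\{0\})^b$, of rank $\deg\phi\cdot\operatorname{rk}\mathcal L$.

Along any disc in this space, the cover splits over the subdisc of radius $e^{-c_0}$. Applying Definition 1.1 to each sheet gives $c(\mathcal M)\leq c_0+c(\mathcal L)$. Choose an integer $d$ prime to $p$ with
$$c(\mathcal M)/\log\kappa<d\leq c(\mathcal M)/\log\kappa+2 .$$
We have to bound $h^i(\mathbb B^n,j_!\mathcal M)$.

For $0<\epsilon<1$, let $u_\epsilon$ be the inclusion of the open subset $\{|z_s|>\epsilon\text{ for all }s\}$ of $\mathbb B^n$. For $I\subset\{1,\dots,b\}$, let $B_{\epsilon,I}\subset\mathbb B^n$ be defined by $|z_s|\geq\epsilon$ for all $s$, with equality for $s\in I$. There is an exact sequence
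$$0\to u_{\epsilon!}\mathcal M\to\mathcal M|_{B_{\epsilon,\emptyset}}\to\bigoplus_{|I|=1}\mathcal M|_{B_{\epsilon,I}}\to\bigoplus_{|I|=2}\mathcal M|_{B_{\epsilon,I}}\to\cdots .$$
After rescaling the coordinates, each $B_{\epsilon,I}$ is a closed box $\overline\Omega(1)$, and $\mathcal M$ is defined on the corresponding $\Omega(\kappa)$. The constant in Theorem 5.1 does not depend on the parameters $R_j$. Hence
$$h^i(\mathbb B^n,u_{\epsilon!}\mathcal M)\leq2^b\,C_n\,d^{\min(i,n)}\operatorname{rk}\mathcal M,$$
uniformly in $\epsilon$. We have $j_!\mathcal M=\varinjlim u_{\epsilon!}\mathcal M$, and cohomology on a compact space commutes with filtered colimits. So the same bound holds for $j_!\mathcal M$. This proves the case $e=0$.

Suppose now that $e>0$, and put $Z=\{y_1=0\}$. If $V\cap Z=\emptyset$, we replace $Y$ by $Y-Z$, which lowers $e$. Otherwise choose $\epsilon$ as in Lemma 6.3, and write $V$ as the union of $V\cap\{|y_1|\leq\epsilon\}$ and $V\cap\{|y_1|\geq\epsilon\}$.

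The second domain and the intersection of the two are overconvergent affinoids in $Y-Z$. The induction hypothesis applies to them. By Lemma 6.3, the first domain is $\mathbb B(\epsilon)\times V_0$ inside $\mathbb D(2\epsilon)\times Z_0$, compatibly with all the coordinates. The induction hypothesis applies to it, with $(m,e,b)$ replaced by $(m-1,e-1,b+1)$ and $\kappa$ by $\min(\kappa,2)$. The Mayer–Vietoris sequence concludes the proof. ∎

### Proof of Theorem 1.2

The sheaf $\mathcal F$ has a finite filtration whose graded pieces are the extensions by zero of its restrictions to the strata. It suffices to bound each piece. In the normal crossings case, the closure of a stratum is smooth and its boundary has strict normal crossings. Proposition 6.4 then applies directly.

Assume that $K$ has characteristic zero. By the Mayer–Vietoris spectral sequence, we may assume that $X$ is the interior of an affinoid $\mathcal M(A)$, and that $\Sigma$ comes from a stratification of $\operatorname{Spec}A$. After refining $\Sigma$, we may assume that the strata are regular and irreducible.

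Let $S$ be a stratum. The ring $A$ is excellent of characteristic zero. By [Tem], there is a proper morphism from a regular scheme onto the closure of $S$ that is an isomorphism over $S$, and for which the complement of $S$ is a strict normal crossings divisor. Analytifying and restricting over $X$ gives a proper morphism $f:\widetilde X\to X$. The space $\widetilde X$ is smooth of pure dimension at most $n$, and $S$ is the complement of a strict normal crossings divisor $\widetilde D\subset\widetilde X$.

Write $j_S$ and $\widetilde\jmath$ for the inclusions of $S$ in $X$ and in $\widetilde X$. By proper base change,
$$H^i(Q,j_{S!}\mathcal F|_S)=H^i(f^{-1}(Q),\widetilde\jmath_!\mathcal F|_S).$$
The triple $(\widetilde X,\widetilde D,f^{-1}(Q))$ does not depend on $\mathcal F$, and it is bounded by Proposition 6.4. ∎

**Remark 6.5.** The proof is local on $X$. In Theorem 1.2, one may therefore replace $c(\mathcal F)$ by the supremum of the conductors of $\mathcal F$ on the members of any fixed open cover of $X$. The constant then depends on the cover.

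### Proof of Theorem 1.4

For (1), we have $h^i(f^{-1}(Q),\mathbb F_\ell)=h^i(Q,f_*\mathbb F_\ell)$. The local system $f_*\mathbb F_\ell$ has rank $N$, and Proposition 2.3(1) bounds its conductor by a constant times $\log N$. Theorem 1.2 gives the estimate, uniformly in $\ell$.

For (2), apply Proposition 2.3(2) on each stratum, and then Theorem 1.2. Since $\nu\geq1$, the term $1+c(\mathcal F)$ is at most a constant times $\nu+\log r$. ∎
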